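\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{trace}

\begin{document}
\title[Optimal growth for Lipschitz regularity]{The optimal growth for Lipschitz regularity of strictly elliptic equations with Hamiltonians bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How fast may a Hamiltonian grow if the solutions of a strictly elliptic Hamilton--Jacobi equation are to be Lipschitz continuous, when no regularity, convexity or other structure is assumed? The classical answer is the essentially quadratic condition of Bernstein and Nagumo. We show that for Hamiltonians bounded from below, in particular for coercive ones, the answer is different and depends on the dimension. In the plane, a gradient bound holds for the class $-C\le H(x,p)\le C\Phi(|p|)$ if and only if $\int^\infty\Phi^{-1/3}=\infty$, so the natural growth is cubic. In dimension $N\ge4$ the necessary and sufficient condition is $\int^\infty(s^2/\Phi)^{\frac{N-3}{N-2}}ds/s=\infty$. In dimension three the bound holds for $\Phi=s^2e^{b\sqrt{\log s}}$ if and only if $b<2$. Planar solutions are moreover $C^{0,1/2}$ whatever the growth of $H$. We apply these results to the ergodic problem and to the large time behavior of the evolution equation.
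\end{abstract}

\maketitle

\section{Introduction}

This paper determines when the growth of $H$ alone yields gradient bounds, uniform in $\e>0$ and in $t$, for the viscosity solutions of
\begin{equation}\label{stat}
\e v^\e-\tr(A(x)D^2v^\e)+H(x,Dv^\e)=0,\qquad x\in\T^N,
\end{equation}
and
\begin{equation}\label{evol}
u_t-\tr(A(x)D^2u)+H(x,Du)=0\ \text{ in }\T^N\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
Throughout, $N\ge2$, $\cL u=\tr(A(x)D^2u)$, and $A$ is symmetric with
\begin{equation}\label{ell}
\nu I\le A(x)\le\nu^{-1}I,\qquad |A(x)-A(y)|\le\nu^{-1}|x-y|
\end{equation}
for some $\nu\in(0,1]$. The only information on $H$ is
\begin{equation}\label{growth}
-\Lambda(1+|p|^2)\le H(x,p)\le\Lambda\,\Phi(|p|),
\end{equation}
where
\begin{equation}\label{Phi}
\begin{gathered}
\Phi:[0,\infty)\to[1,\infty)\text{ is continuous and constant on }[0,1],\\
\Phi(s)/s^2\text{ is nondecreasing on }[1,\infty).
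\end{gathered}
\end{equation}
The lower bound in \eqref{growth} holds for every coercive continuous Hamiltonian on the torus.

We first review what is known. For $|H|\le\Phi(|p|)$, the classical condition for gradient bounds is that of Bernstein and Nagumo, $\int^\infty s\,ds/\Phi(s)=\infty$, and most of the theory is written for quadratic growth \cite{Na,Se,GT}. One-dimensional examples, in which $H$ changes sign, show that the condition cannot be weakened. For faster growth, the coercivity $H\ge|p|^q/C-C$ with $q>2$ gives H\"older continuity of exponent $\frac{q-2}{q-1}$, by Capuzzo Dolcetta, Leoni and Porretta \cite{CLP}. The known Lipschitz bounds ask for more. The Bernstein method and its weak form need differentiability or convexity-type structure \cite{Li,Ba1,BS,CLP,AT,Ba3}. The Ishii--Lions method needs some continuity in $x$ of the superquadratic part of $H$ \cite{IL,Ba2}.

The work closest to ours is that of Ley and Nguyen \cite{LN}, who combine the Ishii--Lions method with a preliminary H\"older bound. They allow arbitrary growth, but the part of $H$ which has no modulus of continuity in $x$ must be $O(|p|^2)$, or $o(|p|^q)$ when $H\ge|p|^q/C-C$. Under growth conditions alone they construct H\"older continuous solutions. Continuity of the leading coefficient is also assumed in the maximal regularity theory of Cirant and Verzini \cite{CV} and in the recent nonlocal extension \cite{CLLT} of \cite{LN}. To our knowledge, it was not known whether coercivity can replace such assumptions, even for
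\begin{equation}\label{model}
-\Delta u+a(x)|Du|^q=f(x),\qquad C^{-1}\le a\le C,\quad |f|\le C .
\end{equation}

Our estimates are local, and they use the equation only through the two viscosity inequalities
\begin{equation}\label{ineq}
-\Lambda(1+|Du|^2)\le\cL u\le\Lambda\,\Phi(|Du|).
\end{equation}
The left one is required of test functions touching $u$ from above, and the right one of test functions touching from below. The growth condition is
\begin{equation}\label{G}
\left\{
\begin{array}{ll}
\displaystyle\int_1^\infty\frac{ds}{\Phi(s)^{1/3}}=\infty&\text{if }N=2,\\[4mm]
\Phi(s)\le Cs^2e^{b\sqrt{\log s}}\ \text{ for $s\ge1$, with some }b<2\quad&\text{if }N=3,\\[2mm]
\displaystyle\int_1^\infty\Big(\frac{s^2}{\Phi(s)}\Big)^{\frac{N-3}{N-2}}\frac{ds}{s}=\infty&\text{if }N\ge4.
\end{array}\right.
\end{equation}

\begin{thm}\label{main}
Assume \eqref{ell}, \eqref{Phi} and \eqref{G}. Every bounded continuous viscosity solution of \eqref{ineq} in $B_1\subset\R^N$ is Lipschitz continuous in $B_{1/2}$, with a constant depending only on $N,\nu,\Lambda,\Phi$ and an upper bound for $\osc_{B_1}u$.
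\end{thm}

The condition is sharp, even for smooth periodic solutions and coercive Hamiltonians.

\begin{thm}\label{sharp}
Assume \eqref{Phi}. Suppose that $N\ne3$ and \eqref{G} fails, or that $N=3$ and $\Phi(s)\ge s^2e^{2\sqrt{\log s}}$ for $s\ge1$. Then there are $\lambda\ge1$ and uniformly bounded sequences $v_n\in C^\infty(\T^N)$ and $a_n,f_n\in C(\T^N)$, with $a_n\ge0$, such that
\[
-\Delta v_n+\lambda^{-1}|Dv_n|^2+a_n(x)\Phi(|Dv_n|)=f_n(x)\ \text{ in }\T^N,\qquad |Dv_n|_\infty\to\infty .
\]
If $N\ge4$, the sequence $(v_n)$ is not even equicontinuous.
\end{thm}

In low dimensions a modulus of continuity survives beyond the threshold.

\begin{thm}\label{holder}
Assume \eqref{ell} and let $u\in C(B_1)$ be bounded.

{\rm(i)} Let $N=2$. Suppose that, in the viscosity sense, $\cL u\ge-\Lambda(1+|Du|^2)$, and $\cL u\le\Lambda$ where $|Du|\le1$. Then $|u(x)-u(y)|\le C|x-y|^{1/2}$ in $B_{1/2}$. The exponent is optimal.

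{\rm(ii)} Let $N=3$. Suppose that $u$ satisfies \eqref{ineq} with $\Phi(s)=\max(1,s)^q$ for some $q\ge2$. Then $|u(x)-u(y)|\le C\big(\log\frac2{|x-y|}\big)^{-\alpha}$ in $B_{1/2}$, for some $\alpha>0$.

The constants depend only on $\nu,\Lambda$, an upper bound for $\osc_{B_1}u$ and, in {\rm(ii)}, on $q$.
\end{thm}

\begin{cor}\label{power}
Let $q>1$. The continuous viscosity solutions of all equations \eqref{model} are locally Lipschitz if and only if $q\le2$, or $N=2$ and $q\le3$.
\end{cor}

Let us describe the strategy informally. After a change of unknown, $u$ is almost subharmonic and has no local minimum. Hence every sphere centered at a given point contains a point where $u$ is lower than at the center: a \emph{valley} leaves from every point. The upper bound on $H$ shows that a valley which descends with slope at most $\tau$ has width at least $\ell\approx\tau/\Phi(\tau)$. So at each scale either the valley is steep, and the minimum of $u$ over concentric balls changes quickly, or it is wide, and it pulls the maximum down. The dimension enters through the capacity of a tube of length $r$ and width $\ell$. Its relative size is $(\ell/r)^{N-3}$ if $N\ge4$ and $1/\log(r/\ell)$ if $N=3$. In the plane a valley of zero width already gives the exponent $1/2$, which is the scaling exponent of cubic growth, and the width adds a gain of order $\ell/r$. Optimizing in $\tau$ leads to \eqref{G}. For Theorem~\ref{sharp} we build the thinnest admissible valley and take a subharmonic envelope.

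Several tools are borrowed. The exponent $1/2$ is that of the $\cos\pi\rho$ theorem and of Beurling's projection estimate \cite{Ha}. We obtain it from a differential inequality in the style of Carleman, close to Bonnet's monotonicity formula \cite{Bo}. The width of the valley comes from Savin's measure estimate \cite{Sa}, the final step uses the Ishii--Lions method, and the examples for $N\ge3$ are relatives of Lebesgue's spine. The new ingredients are the valley alternative, its exact quantification and the matching examples.

A few comments are in order. For $\Phi\sim s^3(\log s)^a$ in the plane, the gradient bound holds if and only if $a\le3$. For $\Phi\sim s^2(\log s)^a$ and $N\ge4$, it holds if and only if $a\le\frac{N-2}{N-3}$. So \eqref{G} goes beyond the Bernstein--Nagumo condition in every dimension. For $N=3$ we locate the threshold exactly in the scale $s^2e^{b\sqrt{\log s}}$, but we do not give a criterion for every $\Phi$. Theorem~\ref{main} does not contain the theorems of \cite{LN}, which trade regularity in $x$ for faster growth. Theorem~\ref{sharp} and Corollary~\ref{power} show exactly when such a trade is unavoidable.

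As applications, we solve the ergodic problem and prove large time convergence for \eqref{evol} when $H$ is continuous, superlinear and satisfies \eqref{growth} and \eqref{G}. On $\T^2$ the ergodic problem is solvable for \emph{every} continuous superlinear Hamiltonian, as in the first-order theory of Lions, Papanicolaou and Varadhan \cite{LPV}.

Section~\ref{s2} contains the proofs of the estimates, Section~\ref{s3} the examples and Section~\ref{s4} the applications. Three lemmas of a standard nature are proved in the Appendix.

\section{Gradient bounds for the stationary equation}\label{s2}

In this section, $c$ and $C$ denote positive constants with the dependence stated in the theorems.

\subsection{Normalization}
Let $u$ solve \eqref{ineq} and fix $x_0\in B_{1/2}$. With $\lambda=1+\Lambda/\nu$, the function $w=e^{\lambda(u-\inf u)}$ satisfies $|Du|\le|Dw|$ and
\[
\cL w=\lambda w(\cL u+\lambda ADu\cdot Du).
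\]
Hence $-C\le\cL w\le C\Phi(|Dw|)$ in the viscosity sense. An affine change of variables gives $x_0=0$ and $A(0)=I$, with a new value of $\nu$. We have $\cL w\le C$ where $|Dw|\le c$. So, if $\Lambda_1$ is large, the function $w-\Lambda_1|x|^2$ has no local minimum in the ball $\{2\Lambda_1|x|<c\}$.

We rename this function $u$, subtract $u(0)$, and replace $\Phi(s)$ by $C\Phi(C\max(1,s))$. This last change preserves \eqref{Phi} and \eqref{G}. Then, in a ball $B_{2R_0}$ whose radius we are free to decrease,
\begin{gather}
A(0)=I,\quad u(0)=0,\quad|u|\le C,\quad\cL u\ge-C,\quad u\text{ has no local minimum},\label{N1}\\
|\cL u|\le\Phi(|Du|).\label{N2}
\end{gather}
The hypotheses of Theorem~\ref{holder}(i) suffice for \eqref{N1}. Since $x_0$ is arbitrary, Theorem~\ref{main} reduces to
\begin{equation}\label{goal}
\limsup_{x\to0}|u(x)|/|x|\le C ,
\end{equation}
and Theorem~\ref{holder} reduces to bounds for $\osc_{B_r}u$.

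By \eqref{N1}, the minimum
\[
m(\rho)=\min_{\overline B_\rho}u\le0
\]
is attained at a point $z_\rho\in\partial B_\rho$. Comparison with a paraboloid gives
\begin{equation}\label{maxp}
\max_{\overline B_\rho}u\le\max_{\partial B_\rho}u+C\rho^2 .
\end{equation}

\subsection{Preliminary lemmas}
The three lemmas below are proved in the Appendix. The first one will terminate our iterations.

\begin{lem}\label{small}
There is $K_1=K_1(N,\nu)\ge1$ with the following property. If \eqref{N2} holds in $B_r$, $r\le1$, and if $\osc_{B_r}u\le sr$ and $r\Phi(K_1s)\le s$, then $|u(x)-u(0)|\le K_1s|x|$ in $B_{r/2}$.
\end{lem}

The second one measures the width of the valley. Given $\tau,\ell>0$, call a radius $\rho\le R_0-\ell$ \emph{good} if $m(\rho)-m(\rho+\ell)\le\tau\ell$.

\begin{lem}\label{width}
Assume \eqref{N1}, \eqref{N2} and $\ell\,\Phi(5\tau)\le\tau$. If $\rho$ is good, then the compact set
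\[
S_\rho=\{x\in\overline B_\ell(z_\rho):\ u(x)\le m(\rho)+\tau\ell\}
\]
has measure at least $c_1\ell^N$, where $c_1=c_1(N,\nu)>0$.
\end{lem}

Since $m$ is nonincreasing,
\begin{equation}\label{count}
\text{at most }\frac{m(r)-m(R)}{\tau\ell}\text{ of the radii }\rho_i=r+i\ell\le R-\ell,\ i\ge0,\text{ are not good.}
\end{equation}

\begin{lem}\label{weak}
Under \eqref{N1}, $u\in H^1_{\rm loc}(B_{2R_0})$, and for all bounded, compactly supported $0\le\varphi\in H^1(B_{2R_0})$,
\begin{equation}\label{wf}
\int ADu\cdot D\varphi\le C\int(1+|Du|)\varphi .
\end{equation}
\end{lem}

The usual choice $\varphi=\chi^2(u-\inf_{B_{4r}}u)$, with a cut-off function $\chi$, gives
\begin{equation}\label{cacc}
\int_{B_{7r/2}}|Du|^2\le C(\osc_{B_{4r}}u+r)^2\qquad(2r\le R_0).
\end{equation}

\subsection{Proof of Theorems \ref{main} and \ref{holder} when $N=2$}
Set
\[
v=u^+,\qquad\cD(\rho)=\rho^2+\int_{B_\rho}|Dv|^2 .
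\]
The function $v$ vanishes at $z_\rho$, hence somewhere on every circle $\partial B_\rho$. Steps 1 and 2 use only \eqref{N1}.

\smallskip
\noindent{\it Step 1. The energy controls the oscillation.} We claim that
\begin{equation}\label{osc}
\osc_{B_r}u\le C\sqrt{\cD(4r)}\qquad(4r\le R_0).
\end{equation}
For a suitable $\rho\in(2r,4r)$ we have $\max_{\partial B_\rho}v\le\int_{\partial B_\rho}|Dv|\le C\sqrt{\cD(4r)}$. By \eqref{maxp}, $M:=\max_{\overline B_{2r}}u\le C\sqrt{\cD(4r)}$.

Next, $w=M+r-u\ge r$ in $B_{2r}$. Taking $\varphi=\chi^2/w$ in \eqref{wf} and using Young's inequality, we get $\int_{B_{3r/2}}|D\log w|^2\le C$. Therefore $\max w\le C\min w$ on some circle $\partial B_\rho$ with $r<\rho<3r/2$. On this circle $\max w\ge-m(r)$, while $\min w\le M+r+Cr^2$ by \eqref{maxp} and $u(0)=0$. Thus $-m(r)\le C(M+r)$, and \eqref{osc} follows.

\smallskip
\noindent{\it Step 2. A monotonicity formula.} For $t\ge0$, let $\theta_t(\rho)$ be the minimum of $\pi$ and the angular measure of $\{u\le t\}\cap\partial B_\rho$. We claim that, for a suitable $C_0$, the function $E(\rho)=e^{C_0\rho}\cD(\rho)/\rho$ satisfies
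\begin{equation}\label{mono}
\frac{\rho E'(\rho)}{E(\rho)}\ge\frac{\theta_t(\rho)}{2\pi}-\frac{4t}{\sqrt{\cD(\rho)}}\qquad\text{for a.e. }\rho<R_0\text{ and all }t\ge0 .
\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(\partial B_\rho)$, and let $v_T$ and $v_n$ be the tangential and normal derivatives. Write $\theta=\theta_t(\rho)$ and $I_\rho=\|Dv\|^2$, so that $\cD'=I_\rho+2\rho$. The function $(v-t)^+$ vanishes at $z_\rho$, and each arc on which it is positive has length at most $(2\pi-\theta)\rho$. Wirtinger's inequality on these arcs gives
\begin{equation}\label{wirt}
\|v\|\le\Big(2-\frac\theta\pi\Big)\rho\|v_T\|+t\sqrt{2\pi\rho}.
\end{equation}
In particular $\|v\|\le2\rho\|v_T\|$. After integration in the radius, this shows that $\int_{B_\rho}v(1+|Dv|)\le C\rho\cD(\rho)$.

Test \eqref{wf} with $v$ times radial cut-off functions tending to the indicator of $B_\rho$. For a.e. $\rho$ we obtain
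\[
\int_{B_\rho}ADv\cdot Dv\le\int_{\partial B_\rho}v\,ADv\cdot n+C\rho\cD(\rho).
\]
Now use $|A-I|\le C\rho$, \eqref{wirt} and $2\|v_T\|\|v_n\|\le I_\rho$:
\[
(1-C\rho)\cD\le\rho^2+\Big(1-\frac\theta{2\pi}\Big)\rho I_\rho+t\sqrt{2\pi\rho I_\rho}+C\rho^2I_\rho .
\]
Since $1-\theta/2\pi\ge1/2$, it follows that
\[
\cD\le(1+C\rho)\Big[\Big(1-\frac\theta{2\pi}\Big)\rho\cD'+t\sqrt{2\pi\rho\cD'}\Big].
\]
The case $t=0$ shows that $\rho\cD'\ge\cD/2$ if $R_0$ is small. Hence $\sqrt{2\pi\rho\cD'}\le4\rho\cD'/\sqrt\cD$. Using $(1-x)^{-1}\ge1+x$ for $x<1$, we conclude that
\[
\frac{\rho\cD'}{\cD}\ge1+\frac\theta{2\pi}-\frac{4t}{\sqrt\cD}-C_0\rho ,
\]
which is \eqref{mono}.

Thus $E$ is nondecreasing, and $E(R_0)\le C$ by \eqref{cacc}. With \eqref{osc} we get $\osc_{B_r}u\le C\sqrt r$, which is the estimate in Theorem~\ref{holder}(i). The optimality of the exponent is shown in Section~\ref{s33}.

\smallskip
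\noindent{\it Step 3. The gain coming from the valley.} Let $16r\le R_0$ and $s=\sqrt{E(16r)/(16r)}\ge1$. By \eqref{osc}, there is $C_1\ge1$ such that
\begin{equation}\label{osc2}
\osc_{B_{4r}}u\le C_1sr .
\end{equation}
We claim that there are $\eta\in(0,1/5]$ and $c>0$ such that
\begin{equation}\label{gain}
0<\tau\le\eta s\ \text{ and }\ \Phi(5\tau)\le\frac sr\quad\Longrightarrow\quad E(r)\le\Big(1-c\,\frac\tau s\Big)E(16r).
\end{equation}
It is enough to prove $\log(E(16r)/E(r))\ge c\tau/s$. We may assume $E(r)\ge E(16r)/2$. Then $\cD(\rho)\ge s^2r^2$ for $\rho\ge r$, if $R_0$ is small. Put $\ell=\tau r/s\le r/5$ and $d=\tau r/4$, and note that $\ell\Phi(5\tau)\le\tau$.

\emph{First case: $m(2r)\ge-d$.} There are at least $r/(2\ell)$ radii $\rho_i=r+i\ell$ with $i\ge1$ and $\rho_i+\ell\le2r$. By \eqref{count}, at least $r/(4\ell)$ of them are good. The corresponding sets $S_{\rho_i}$ lie in $\{u\le\tau\ell\}\cap\{r\le|x|\le2r\}$, and each point belongs to at most three of them. By Lemma~\ref{width}, their union has area at least $c_1r\ell/12$. Hence, with $t=\tau\ell$,
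\[
\int_r^{2r}\frac{\theta_t(\rho)}{2\pi}\frac{d\rho}\rho\ge c\,\frac\ell r=c\,\frac\tau s,\qquad
\int_r^{2r}\frac{4t}{\sqrt{\cD(\rho)}}\frac{d\rho}\rho\le\frac{4\tau\ell}{sr}\le4\eta\,\frac\tau s .
\]
For $\eta$ small, \eqref{mono} gives the claim.

\emph{Second case: $m(2r)<-d$.} Let $w=\min((u+d)^+,d)$. Take $\varphi=\chi w$ in \eqref{wf}, where $\chi=1$ in $B_{3r}$ and $\chi$ is supported in $B_{7r/2}$. By \eqref{cacc} and \eqref{osc2},
\[
\int_{B_{3r}}|Dw|^2\le Cd\int_{B_{7r/2}}\Big(1+\frac{|Du|}r\Big)\le Cdsr .
\]
So $\int_{\partial B_\rho}|Dw|^2\le Cds$ for $\rho$ in a subset of $(2r,3r)$ of measure at least $r/2$. On such a circle $w(z_\rho)=0$. Either $u<0$ on the whole circle, or $w$ also takes the value $d$ there. In the latter case the Cauchy--Schwarz inequality gives
\[
d^2\le Cds\,\mathcal H^1(\{u<0\}\cap\partial B_\rho).
\]
In both cases $\theta_0(\rho)\ge c\tau/s$, and \eqref{mono} with $t=0$ gives the claim.

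\smallskip
\noindent{\it Step 4. Iteration.} Take $R_0<1/\Phi(1)$. Set $r_j=16^{-j}R_0$, $E_j=E(r_j)$ and $s_j=\sqrt{E_j/r_j}\ge1$, and define $\xi_j>1$ by
\[
\Phi(\xi_j)=\frac{s_j}{r_{j+1}}=\frac{16s_j^3}{E_j}.
\]
As $E_{j+1}\le E_j$, we have $\Phi(\xi_{j+1})\le64\Phi(\xi_j)$, hence $\xi_{j+1}\le8\xi_j$ by \eqref{Phi}. Let $K=K_1C_1$, and let $J\le\infty$ be the first index with $\xi_J\ge Ks_J$.

For $j<J$, apply \eqref{gain} with $r=r_{j+1}$ and $\tau=\eta\xi_j/K$:
\[
E_j^{1/3}-E_{j+1}^{1/3}\ge c\,E_j^{1/3}\frac{\xi_j}{s_j}\ge c\,\frac{\xi_j}{\Phi(\xi_j)^{1/3}}\ge c\int_{\xi_j}^{\xi_{j+1}}\frac{d\xi}{\Phi(\xi)^{1/3}} .
\]
Summing, we find $\int_{\xi_0}^{\xi_j}\Phi^{-1/3}\le CE_0^{1/3}\le C$ for every finite $j\le J$. Since $\xi_0\le C$, condition \eqref{G} yields $\xi_j\le C$ for these $j$. But $\Phi(\xi_j)\ge1/r_{j+1}\to\infty$, so $J$ is finite. By \eqref{osc2} and the definition of $J$, Lemma~\ref{small} applies in $B_{r_{J+1}}$ with $s=C_1s_J$. It gives \eqref{goal} with the constant $Ks_J\le\xi_J\le C$. \qed

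\subsection{Proof of Theorems \ref{main} and \ref{holder} when $N\ge3$}
Set $\omega(r)=\osc_{\overline B_r}u+r$.

\begin{lem}\label{decay}
Let $\beta\in(0,1)$. There are $k\ge8$ and $R_0,c,C_*>0$ such that the following holds. Suppose that $R=kr\le R_0$, $0<\ell\le r/4$, $\ell\Phi(5\tau)\le\tau$ and $m(r)-m(R)\le\tau r/4$. Then
\[
\omega(r)\le(1-\kappa)\,\omega(R)+\kappa\tau\ell,\qquad
\kappa=\begin{cases}\dfrac{\beta\log k}{2\log(r/\ell)+C_*}&\text{if }N=3,\\[3mm] c\,(\ell/r)^{N-3}&\text{if }N\ge4.\end{cases}
\]
\end{lem}

\begin{proof}
Let $\varrho=|A(y)^{-1/2}(x-y)|$ and $\Gamma(x,y)=\varrho^{2-N}-\varrho^{5/2-N}$. Freezing the coefficients at $y$, we find
\[
\cL_x\Gamma\ge\tfrac12\big(N-\tfrac52\big)\varrho^{1/2-N}-C\varrho^{1-N}\ge0
\]
for $x\ne y$ in $B_{R_0}$, if $R_0$ is small. Moreover $\Gamma=(1+O(\sqrt{R_0}))|x-y|^{2-N}$ there.

Let $G$ be the set of $i\ge0$ such that $\rho_i=r+i\ell\le R/2-\ell$ is good. By \eqref{count}, at most $r/(4\ell)$ indices in this range are missing from $G$. Put $S_i=S_{\rho_i}$, $S=\bigcup_{i\in G}S_i\subset\overline B_{R/2}$ and
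\[
V(x)=\sum_{i\in G}\frac\ell{|S_i|}\int_{S_i}\Gamma(x,y)\,dy .
\]
The function $V$ is continuous and nonnegative. Outside $S$ it is $C^2$, with $\cL V\ge0$. We estimate it in three regions.

Let $x\in\overline B_R$. At most five indices satisfy $|\rho_i-|x||\le2\ell$. Each contributes at most $C\ell^{3-N}$, because $S_i$ lies in a ball of radius $\ell$ and $|S_i|\ge c_1\ell^N$. For the other indices, $|x-y|\ge|\rho_i-|x||-\ell$ on $S_i$. Hence
\[
V_2:=\max_{\overline B_R}V\le(1+C\sqrt{R_0})\,\ell^{3-N}\Big(C+2\sum_{1\le n\le R/\ell}n^{2-N}\Big).
\]
The total mass is at most $R/2$, so
\[
V_1:=\max_{\partial B_R}V\le2(R/2)^{3-N}.
\]
Finally, $|x-y|\le\rho_i+\ell+r$ for $x\in\overline B_r$ and $y\in S_i$. The worst case is the one in which the first indices are missing, so
\[
V_0:=\min_{\overline B_r}V\ge(1-C\sqrt{R_0})\int_{3r}^{R/2}\rho^{2-N}d\rho .
\]
Choose $k$ large, then $R_0$ small, and then $c$ small or $C_*$ large. These three bounds give $(V_0-V_1)/V_2\ge\kappa$, and we can arrange that $\kappa\le1/2$.

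Let $M=\max_{\overline B_R}u$ and $h=M-m(r)-\tau\ell$. On $S$ we have $u\le M-h$. If $h>0$, comparison in $B_R\setminus S$ with a classical strict supersolution gives
\[
u\le M-h\,\frac{V-V_1}{V_2}+C(R^2-|x|^2)\quad\text{in }\overline B_R .
\]
Therefore $\max_{\overline B_r}u\le M-\kappa h+CR^2$, which is also true if $h\le0$. Subtracting $m(r)$, we get
\[
\osc_{\overline B_r}u\le(1-\kappa)(M-m(r))+\kappa\tau\ell+CR^2 .
\]
The lemma follows, since $M-m(r)\le\osc_{\overline B_R}u$ and $r+CR^2\le R/2\le(1-\kappa)R$.
\end{proof}

With $k$ and $R_0$ from the lemma and $K=\max(K_1,20k)$, set
\[
r_j=k^{-j}R_0,\qquad\omega_j=\omega(r_j),\qquad s_j=\frac{\omega_j}{r_j}\ge1,\qquad\delta_j=\frac{s_j}{r_j\Phi(Ks_j)}.
\]
Note that $s_{j+1}\le ks_j$. Let $J\le\infty$ be the first index with $\delta_J\ge1$. By Lemma~\ref{small}, \eqref{goal} will follow if we show that $J<\infty$ and $s_J\le C$. Below, Lemma~\ref{decay} is always applied with $R=r_j$ and $r=r_{j+1}$.

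\smallskip
\noindent{\it The case $N\ge4$.} Let $\gamma=\frac{N-3}{N-2}$. We claim that
\begin{equation}\label{rec}
\omega_{j+1}\le(1-c\,\delta_j^\gamma)\,\omega_j\qquad(j<J).
\end{equation}
If $\delta_j^\gamma s_j<1$, this follows from $\omega_{j+1}\le\omega_j-r_j/2$. Otherwise take $\tau=\delta_j^\gamma s_j/5$ and $\ell=\delta_j^{1-\gamma}r/5$. By \eqref{Phi},
\[
\Phi(5\tau)\le\delta_j^{2\gamma}\Phi(s_j)\le\delta_j^{2\gamma-1}s_j/r_j ,
\]
so $\ell\Phi(5\tau)\le\tau$. If $m(r)-m(R)>\tau r/4$, then $\omega_{j+1}\le\omega_j-\tau r/4$, which gives \eqref{rec}. If not, Lemma~\ref{decay} applies, with $\tau\ell\le\omega_j/2$ and $\kappa=c\,\delta_j^{(1-\gamma)(N-3)}=c\,\delta_j^\gamma$. This proves \eqref{rec}.

Since $\omega_j\delta_j=s_j^2/\Phi(Ks_j)$ and $s^2/\Phi(Ks)$ is nonincreasing for $s\ge1$, we obtain
\[
\omega_j^\gamma-\omega_{j+1}^\gamma\ge c\Big(\frac{s_j^2}{\Phi(Ks_j)}\Big)^\gamma\ge c\int_{s_j}^{s_{j+1}}\Big(\frac{s^2}{\Phi(Ks)}\Big)^\gamma\frac{ds}s .
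\]
Summing and using \eqref{G}, we get $s_j\le C$ for every finite $j\le J$. Then $\delta_j\ge c/r_j$ for these $j$, so $J$ is finite.

\smallskip
\noindent{\it The case $N=3$.} We may assume $b>0$. Fix $\beta\in(b/2,1)$. For $j<J$ take
\[
\tau=4ks_j,\qquad\ell=(1-\beta)\delta_jr/4 .
\]
Then $m(r)-m(R)\le\omega_j=\tau r/4$, $\ell\Phi(5\tau)\le s_j\le\tau$ and $\tau\ell\le(1-\beta)\omega_j$. Lemma~\ref{decay} gives $\omega_{j+1}\le(1-\beta\kappa)\omega_j$.

Let $t_j=\log(1/r_j)=t_0+j\log k$. By \eqref{G} and $s_j\le C/r_j$,
\[
0<\log\frac1{\delta_j}\le\log\omega_j+b\sqrt{t_j}+C .
\]
So, for a suitable constant $C_2$, the numbers $Y_j=\log(1/\omega_j)-C_2$ satisfy
\begin{equation}\label{Y}
Y_j<b\sqrt{t_j},\qquad Y_{j+1}-Y_j\ge\frac{\beta^2\log k}{2(b\sqrt{t_j}-Y_j)}\qquad(j<J).
\end{equation}
As $Y_j\ge-C$, the increments are at least $c/\sqrt{j+1}$. Hence there is $j_1\le C$ such that $Y_j\ge1$ whenever $j_1\le j<J$. For these $j$, the inequality $Y_j(b\sqrt{t_j}-Y_j)\le b^2t_j/4$ turns \eqref{Y} into
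\[
Y_{j+1}\ge Y_j\Big(1+\frac{2\beta^2}{b^2}\,\frac{\log k}{t_j}\Big).
\]
It follows that $Y_j\ge c\,t_j^{2\beta^2/b^2}$. Since $2\beta^2/b^2>1/2$, this is compatible with $Y_j<b\sqrt{t_j}$ only for $j\le C$. Thus $J\le C$ and $s_J\le\omega_0/r_J\le C$. Theorem~\ref{main} is proved.

\smallskip
\noindent{\it Proof of Theorem~\ref{holder}{\rm(ii)}.} For every $j$, take $\tau=4ks_j$ and $\ell=\min(r/8,\tau/\Phi(5\tau))$. Then $\tau\ell\le\omega_j/2$. Since $\tau\le C/r_j$ and $\Phi$ has polynomial growth, $\log(r/\ell)\le C(j+1)$. Lemma~\ref{decay} gives $\omega_{j+1}\le(1-\frac c{j+1})\omega_j$, hence $\omega_j\le C(j+1)^{-\alpha}$ for some $\alpha>0$. \qed

\section{Optimality of the growth conditions}\label{s3}

\subsection{A chain of wells}
Fix a unit vector $e$ and put $r_j=2^{-j}$. Let $j_0\ge2$, and let $(\tau_j)_{j\ge j_0}$ be a nondecreasing sequence with $\tau_j\ge1$ and $\tau_j\to\infty$. Define
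\[
\ell_j=\frac{10N\tau_j}{\Phi(\tau_j)},\qquad d_j=\sum_{i\ge j}\tau_ir_i,\qquad T_j=\{x:\operatorname{dist}(x,[r_je,2r_je])\le\ell_j\}.
\]
By \eqref{Phi}, $\ell_j$ is nonincreasing.

\begin{prop}\label{chain}
Suppose that $d_{j_0}<\infty$ and $\ell_j\le r_j/10$ for $j\ge j_0$. Suppose also that there is a subharmonic function $V$ on $\R^N$ such that
\begin{equation}\label{V}
V(0)\ge0,\qquad V\le-5d_j\ \text{ on }T_j\quad\text{for all }j\ge j_0 .
\end{equation}
Then there are sequences $v_n,a_n,f_n$ as in Theorem~\ref{sharp}, with $|Dv_n|_\infty\to\infty$. If $V(0)>0$, then $(v_n)$ is not equicontinuous.
\end{prop}

\begin{proof}
\emph{Step 1. The wells.} Let $g(x)=-\log(1-|x|^2)$ in $B_1$ and $g=+\infty$ elsewhere. For $1/4\le|x|<1$, a direct computation gives $|Dg|\ge1/2$ and $\Delta g\le(8N+1)|Dg|^2$. Consequently, for $1/4\le|x-z|/\ell_j<1$, the function $W=2\tau_j\ell_j\,g((x-z)/\ell_j)$ satisfies
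\begin{equation}\label{well}
|DW|\ge\tau_j,\qquad\Delta W\le\frac{8N+1}{20N}\,\frac{\Phi(\tau_j)}{\tau_j^2}|DW|^2\le\frac12\Phi(|DW|).
\end{equation}

Fix $J\ge j_0+3$. For $j_0\le j\le J$, generation $j$ consists of the balls of radius $\ell_j$ centered at $(r_j+i\ell_j/4)e$, with $0\le i<4r_j/\ell_j$. Their number lies between $4r_j/\ell_j$ and $5r_j/\ell_j$. Number all the balls by increasing distance of the center from $0$. Let $z_n$ be the center of the $n$-th ball, and let $\ell(n),\tau(n)$ be the parameters of its generation. Set
\[
W_n(x)=-\sum_{i\le n}\tau(i)\ell(i)+2\tau(n)\ell(n)\,g\Big(\frac{x-z_n}{\ell(n)}\Big).
\]
Call $\{|x-z_n|\le\ell(n)/4\}$ the core of the $n$-th ball. It is contained in $\{|x-z_{n+1}|\le\ell(n+1)/2\}$, where $g\le\log(4/3)<1/2$. So $W_{n+1}<W_n$ on this core. The last ball does not meet $B=B_{r_{j_0}}$. Hence, at each point of $B$ where $\min_nW_n$ is finite, the minimum is attained only by wells for which \eqref{well} holds at that point.

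If the $n$-th ball belongs to generation $j$, it lies in $T_j$ and $W_n\ge-5d_j$. By \eqref{V}, $V\le W_n$ for all $n$.

\emph{Step 2. The envelope.} Let $M=\sup_BV\in[0,\infty)$ and $\psi=\min(M,\min_nW_n)$, which is a Lipschitz function. Let $u_J$ be the largest subharmonic function in $B$ lying below $\psi$. It solves a classical obstacle problem: it is continuous, and it is harmonic in $\{u_J<\psi\}$. Moreover $\max(V,-5d_{j_0})\le u_J\le M$. Therefore
\begin{equation}\label{values}
u_J(0)\ge V(0),\qquad u_J(r_Je)\le0,\qquad u_J(r_{J-1}e)\le-4\tau_Jr_J=-2\tau_Jr_{J-1}.
\end{equation}

At a contact point, $u_J$ is touched from above by the constant $M$, or by some $W_n$ at a point of the compact set $\{W_n\le M\}$. So $\Delta u_J$ is bounded, and $u_J\in W^{2,p}_{\rm loc}\cap C^1$ for all $p<\infty$. By Step 1 and \eqref{well},
\[
0\le\Delta u_J\le\tfrac12\Phi(|Du_J|)\quad\text{a.e. in }B .
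\]
Only the generations $j\le j_0+2$ meet the annulus $\{r_{j_0}/2<|x|<r_{j_0}\}$. In this annulus, therefore, $\Delta u_J$ is bounded and $Du_J$ is locally bounded, uniformly in $J$.

\emph{Step 3. Smooth periodic solutions.} Mollify $u_J$ at a sufficiently small scale. Since $Du_J$ is continuous and $\Phi\ge1$, we get a smooth function $\tilde u_J$ on $\{|x|<0.9\,r_{j_0}\}$, as close as we wish to $u_J$ in $C^1$, with $0\le\Delta\tilde u_J\le\Phi(|D\tilde u_J|)$. Put
\[
\lambda=M+1+5d_{j_0},\qquad Z=M+1-\tilde u_J\in[1,\lambda],\qquad w_J=-\lambda\log Z .
\]
Then $|Dw_J|\ge|D\tilde u_J|$ and
\[
\Delta w_J=\lambda^{-1}|Dw_J|^2+\lambda Z^{-1}\Delta\tilde u_J=\lambda^{-1}|Dw_J|^2+\tilde a_J\,\Phi(|Dw_J|),
\]
where $\tilde a_J$ is continuous and $0\le\tilde a_J\le\lambda$.

Take a smooth cut-off function $\chi$, equal to $1$ for $|x|\le0.6\,r_{j_0}$ and to $0$ for $|x|\ge0.8\,r_{j_0}$. Extend $v_J=\chi w_J$ and $a_J=\chi\tilde a_J$ periodically, and define $f_J$ by the equation of Theorem~\ref{sharp}. Then $f_J$ vanishes outside the annulus $\{0.6\,r_{j_0}\le|x|\le0.8\,r_{j_0}\}$, and it is uniformly bounded by Step 2. By \eqref{values}, we have $|Dv_J|_\infty\ge\tau_J\to\infty$, and $v_J(0)-v_J(r_Je)\ge V(0)/2$ if $V(0)>0$.
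\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
We verify the hypotheses of Proposition~\ref{chain}, always with $j_0$ large enough.

\smallskip
\noindent{\it The case $N=2$.} Define $\tau_j\ge1$ by $\Phi(\tau_j)=r_j^{-3/2}$ and put $\e_j=\tau_j\sqrt{r_j}$. If $s<\tau_j$, then $\sqrt{r_j}\le\Phi(s)^{-1/3}$. Hence
\[
\sum_j\e_j=\int_0^\infty\sum_{j:\,\tau_j>s}\sqrt{r_j}\;ds\le4\int_0^\infty\frac{ds}{\Phi(s)^{1/3}}<\infty .
\]
We have $\ell_j=20\e_jr_j$ and $d_j=\sum_{i\ge j}\e_i\sqrt{r_i}$. Choose $j_0$ so that $\sum_{i\ge j_0}\e_i\le1/200$. Identify $\R^2$ with $\mathbb C$, take $e=-1$, and define, with the principal square root,
\[
F(\zeta)=\zeta-50\sum_{i\ge j_0}\frac{\e_i\,\zeta}{1+\zeta/\sqrt{r_i}}\quad(\operatorname{Re}\zeta\ge0),\qquad V(z)=\operatorname{Re}F(\sqrt z).
\]
Then $|F'-1|\le1/2$. The function $V$ is continuous, vanishes at $0$, and is harmonic off the negative half-axis. Since $\operatorname{Re}F'>0$, it increases in both directions normal to this half-axis. So $V$ is subharmonic in $\mathbb C\setminus\{0\}$, and hence in $\mathbb C$. For $\rho\ge r_j$,
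\[
V(-\rho)=-50\sum_{i\ge j_0}\e_i\sqrt{r_i}\,\frac\rho{\rho+r_i}\le-25d_j .
\]
On $T_j$ we have $|DV|\le\frac34|z|^{-1/2}\le r_j^{-1/2}$. Thus $V\le-25d_j+20\e_j\sqrt{r_j}\le-5d_j$ there.

\smallskip
\noindent{\it The case $N\ge4$.} Let $\phi(s)=\Phi(s)/s^2$ and $\gamma=\frac{N-3}{N-2}$. Define $\tau_j\ge1$ by $\tau_j\phi(\tau_j)^\gamma=1/r_j$. As in the previous case,
\[
\sum_j\tau_jr_j\le1+2\int_1^\infty\frac{ds}{s\,\phi(s)^\gamma}<\infty .
\]
Moreover $(\ell_j/r_j)^{N-3}=(10N)^{N-3}\tau_jr_j\to0$. Set
\[
U_j(x)=\ell_j^{N-3}\int_{r_j}^{2r_j}\frac{d\rho}{|x-\rho e|^{N-2}},\qquad V=2^{-N}+\sum_{j\ge j_0}\big(U_j(0)-U_j\big).
\]
We have $U_j(0)\le(\ell_j/r_j)^{N-3}$, so $V$ is subharmonic and $V(0)=2^{-N}>0$. A point of $T_j$ is within distance $2\ell_j$ of a piece of length $\ell_j$ of the segment $[r_je,2r_je]$. Hence $U_j\ge2^{2-N}$ on $T_j$, and there
\[
V\le2^{-N}+Cd_{j_0}-2^{2-N}\le-5d_{j_0}\le-5d_j .
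\]

\smallskip
\noindent{\it The case $N=3$.} We may assume $\Phi(s)=s^2e^{2\sqrt{\log s}}$ for $s\ge1$, since the functions $\tilde u_J$ built for this $\Phi$ also serve for any larger one. For $0<\rho\le\rho_1$, with $\rho_1$ small, write $t=\log(1/\rho)$ and set
\[
y(t)=\sqrt t\Big(1-\frac1{\log t}\Big),\qquad\vartheta(\rho)=y'(t)e^{-y(t)} .
\]
Then
\[
2\sqrt t\,y'(t)=1-\frac1{\log t}+\frac2{(\log t)^2},\qquad\int_0^\rho\vartheta(\sigma)\frac{d\sigma}\sigma=e^{-y(t)},\qquad\frac d{dt}\log\vartheta=O(t^{-1/2}).
\]
In particular $\vartheta(\rho)/\sqrt\rho$ is nonincreasing in $\rho$. Let $t_j=\log(1/r_j)$ and $\tau_j=\vartheta(r_j)/(t_jr_j)$. For large $j$ this sequence increases to infinity, and $\sqrt{\log\tau_j}=\sqrt{t_j}+O(1)$. Hence
\[
d_j\le\frac{Ce^{-y(t_j)}}{t_j},\qquad\log\frac{r_j}{\ell_j}=\sqrt{t_j}\Big(1+\frac1{\log t_j}\Big)+O(\log t_j).
\]
The function
\[
V(x)=\int_0^{\rho_1}\vartheta(\rho)\Big(\frac1\rho-\frac1{|x-\rho e|}\Big)d\rho
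\]
is subharmonic and vanishes at $0$.

Let $x\in T_j$. For $\rho\ge6r_j$, the bracket is at most $6r_j/\rho^2$ in absolute value, so this range contributes $O(\vartheta(r_j))$. In the range $\rho\le6r_j$, the term $1/\rho$ contributes $(1+O(t_j^{-1/2}))e^{-y(t_j)}$. For the other term, let $\rho_xe$ be the point of $[r_je,2r_je]$ closest to $x$. Then
\[
\int_0^{6r_j}\frac{\vartheta(\rho)\,d\rho}{|x-\rho e|}\ge\int_{|\rho-\rho_x|\le r_j/2}\frac{\vartheta(\rho)\,d\rho}{|\rho-\rho_x|+\ell_j}\ge\big(2-O(t_j^{-1/2})\big)\,\vartheta(r_j)\log\frac{r_j}{2\ell_j}.
\]
With $h=1/\log t_j$, we obtain
\[
V(x)\le e^{-y(t_j)}\Big[1-(1-h+2h^2)(1+h)+O\Big(\frac{\log t_j}{\sqrt{t_j}}\Big)\Big]\le-\frac{h^2}2e^{-y(t_j)}\le-5d_j
\]
for large $j$. This completes the proof. \qed

\subsection{Proof of Corollary \ref{power}}\label{s33}
The positive part follows from Theorem~\ref{main}. For the converse, let $q>2$, with $q>3$ if $N=2$. Set $\alpha=\frac{q-2}{q-1}$ and $\mu=\alpha(\alpha+N-2)$. Since $0<\mu<N-1$, the operator $\Delta_S+\mu$ is invertible on the unit sphere.

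The solution of $(\Delta_S+\mu)G=\delta_e$ is negative near $e$. Indeed, for $N\ge3$ it tends to $-\infty$ at $e$. For $N=2$ it equals $\cos(\alpha\theta)/(2\alpha\sin\pi\alpha)$ for $|\theta|\le\pi$, with the pole at $\theta=\pm\pi$, and $\alpha>1/2$. Approximating $\delta_e$ by smooth positive functions, we find a smooth $g$ which is negative somewhere and satisfies $h:=\Delta_Sg+\mu g>0$. Its mean value is positive, so $g$ changes sign. After adding a small positive constant, we may assume by Sard's theorem that $0$ is a regular value of $g$.

Let $u=|x|^\alpha g(x/|x|)$. Since $(\alpha-1)q=\alpha-2$, for $x\ne0$ we have
\[
\Delta u=a(x)|Du|^q,\qquad a=\frac h{(\alpha^2g^2+|\nabla_Sg|^2)^{q/2}},
\]
and $a$ lies between two positive constants. No $C^1$ function touches $u$ at $0$ from either side, because $g$ changes sign and $\alpha<1$. So $u$ is a viscosity solution of \eqref{model} with $f=0$, and it is no better than $C^{0,\alpha}$. Letting $q\downarrow3$ when $N=2$ shows that the exponent in Theorem~\ref{holder}(i) is optimal. \qed

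\section{Applications}\label{s4}

In this section $A$ is periodic and satisfies \eqref{ell}, and
\begin{equation}\label{sup}
H\in C(\T^N\times\R^N),\qquad H(x,p)/|p|\to+\infty\ \text{ as }|p|\to\infty,\text{ uniformly in }x .
\end{equation}
In particular $H$ is bounded from below. As in \cite{LN}, let $H_n(x,p)=H(x,\pi_np)$, where $\pi_n$ is the projection onto $\overline B_n$. Since $H_n$ is bounded and uniformly continuous, comparison and Perron's method are available for the equations with $H_n$ \cite{CIL}.

We use the oscillation bound \cite[Lemma 2.1]{LN}, in which $\sigma=A^{1/2}$. Suppose that, for some $L>1$,
\[
H(x,p)\ge|p|\Big[H\Big(y,\frac p{|p|}\Big)+|H(\cdot,0)|_\infty+N|x-y||D\sigma|_\infty^2\Big]\quad\text{for all }x,y\in\T^N,\ |p|=L .
\]
Then every continuous solution of \eqref{stat} has oscillation at most $\sqrt NL$. Under \eqref{sup} this hypothesis holds, with one value of $L$, for $H$ and for all $H_n$ with $n\ge L$.

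\subsection{Ergodic problem}
Consider
\begin{equation}\label{erg}
-\tr(A(x)D^2v^0)+H(x,Dv^0)=c,\qquad x\in\T^N .
\end{equation}

\begin{thm}\label{thmerg}
Assume \eqref{ell} and \eqref{sup}.

{\rm(i)} Suppose that $H\le\Lambda\Phi(|p|)$, where $\Phi$ satisfies \eqref{Phi} and \eqref{G}. Then \eqref{stat} has a unique continuous solution, and $|Dv^\e|_\infty\le K$ with $K$ independent of $\e$. There is a unique $c$ for which \eqref{erg} has a continuous solution, and all such solutions are Lipschitz.

{\rm(ii)} If $N=2$, with no further assumption, \eqref{stat} and \eqref{erg} have solutions in $C^{0,1/2}(\T^2)$. If $N=3$ and $H$ has at most polynomial growth in $p$, they have continuous solutions.
\end{thm}

\begin{proof}
Let $v$ be a continuous solution of \eqref{stat}, with $H$ or with $H_n$, $n\ge L$. Testing at its extrema gives $|\e v|\le|H(\cdot,0)|_\infty$, and we know that $\osc v\le\sqrt NL$.

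In case (i), $v$ therefore satisfies \eqref{ineq} with constants independent of $\e$ and $n$, and Theorem~\ref{main} gives $|Dv|_\infty\le K$. For $n\ge K$, a $K$-Lipschitz function solves the equation with $H$ if and only if it solves the one with $H_n$. This proves existence and uniqueness. Along a sequence $\e\to0$, the pair $(-\e v^\e,v^\e-v^\e(0))$ converges to a solution $(c,v^0)$ of \eqref{erg}. Any two continuous solutions of \eqref{erg} are Lipschitz by Theorem~\ref{main}. So they solve the problem with the same $H_n$, and their constants coincide by comparison.

In case (ii), Theorem~\ref{holder} gives a modulus of continuity independent of $n$ and $\e$ for the solutions with $H_n$. Let $n\to\infty$ and then $\e\to0$ along subsequences, and use the stability of viscosity solutions.
\end{proof}

\subsection{The parabolic equation and its large time behavior}

\begin{thm}
Under the assumptions of Theorem~\ref{thmerg}{\rm(i)}, for every $u_0\in C(\T^N)$ problem \eqref{evol} has a unique continuous solution $u$. If $u_0\in C^2(\T^N)$, then $u$ is Lipschitz in $\T^N\times[0,\infty)$. If $H$ is locally Lipschitz in $p$, uniformly in $x$, then $u(\cdot,t)+ct$ converges uniformly to a solution of \eqref{erg} as $t\to\infty$.
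\end{thm}

\begin{proof}
Let $u_0\in C^2$, and let $u_n$ solve \eqref{evol} with $H_n$, for $n$ large. By comparison,
\[
|\partial_tu_n|\le\Lambda_0:=|H(\cdot,Du_0)-\cL u_0|_\infty,\qquad|u_n+ct-v^0|\le|u_0-v^0|_\infty .
\]
The first bound implies $|-\cL u_n+H_n(x,Du_n)|\le\Lambda_0$ in the viscosity sense on each time slice; see the proof of \cite[Lemma 4.3]{LN}. The second one bounds $\osc u_n(\cdot,t)$. By Theorem~\ref{main}, $|Du_n|$ is bounded independently of $n$ and $t$. So, for large $n$, $u=u_n$ is a Lipschitz solution of \eqref{evol}.

A Lipschitz solution can be compared with any continuous solution, because only bounded gradients occur when the variables are doubled. Approximating $u_0\in C(\T^N)$ uniformly by $C^2$ data then gives existence, uniqueness and the contraction property in the sup norm.

By contraction it suffices to prove the convergence for $u_0\in C^2$. In that case $u+ct$ is bounded and Lipschitz, and $H$ may be replaced by $H_n$, which is globally Lipschitz in $p$. The conclusion then follows from the strong maximum principle, by the argument of Barles and Souganidis \cite{BS}; see also \cite[Section 4.3]{LN}.
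\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{small}]
The function $v(x)=u(rx)/(sr)$ has oscillation at most $1$ in $B_1$. With the rescaled matrix, which still satisfies \eqref{ell}, we have $|\cL v|\le1$ where $|Dv|\le K_1$. Let $\Psi(t)=K(t-t^{3/2}/3)$ and $K_1=K+8$. It suffices to show that, for $K=K(N,\nu)$ large,
\[
v(x)-v(y)-\Psi(|x-y|)-8|x|^2-8|y|^2\le0\quad\text{in }\overline B_{1/2}\times\overline B_{1/2}.
\]
A positive maximum would be attained at interior points with $t=|x-y|\in(0,1]$. There $\Psi(t)\le1$, so $Kt\le3/2$.

Apply Ishii's lemma \cite{CIL} to $v-8|\cdot|^2$ and $v+8|\cdot|^2$. The resulting matrices $X,Y$ satisfy the Ishii--Lions trace estimate (\cite{IL}, \cite[Lemma 2.2]{LN}): up to an arbitrarily small error,
\[
\tr(A(x)X-A(y)Y)\le4\nu\Psi''(t)+C(N,\nu)\,t\,\Psi'(t)\le-\nu K+\tfrac32C(N,\nu).
\]
The gradients of the test functions are at most $K_1$. So the viscosity inequalities bound the left-hand side from below by $-2-32N/\nu$. This is a contradiction for $K$ large.
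\end{proof}

\begin{proof}[Proof of Lemma \ref{width}]
We follow \cite[Lemma 2.1]{Sa}. The function $v(x)=(u(z_\rho+\ell x)-m(\rho))/(\tau\ell)$ satisfies $v(0)=0$ and, since $\rho$ is good, $v\ge-1$ in $\overline B_1$. Moreover $\mathcal M^-(D^2v)\le1$ where $|Dv|\le5$. Here $\mathcal M^-$ is Pucci's minimal operator with constants $\nu,\nu^{-1}$.

For $|y|\le1/4$, minimize $v(x)+4|x-y|^2$ over $\overline B_1$. The minimum is at most $1/4$. So every minimum point satisfies $v(x)\le1/4$ and $|x-y|\le\sqrt5/4$. In particular it is an interior point, and the gradient of the test function there has norm $8|x-y|<5$.

Suppose first that $v$ is semiconcave. On the set $F$ of all these minimum points, the map $x\mapsto y=x+Dv(x)/8$ is Lipschitz, and its image is $\overline B_{1/4}$. Almost everywhere on $F$ we have $D^2v\ge-8I$ and $\mathcal M^-(D^2v)\le1$, hence $|D^2v|\le C(N,\nu)$. The area formula gives $|F|\ge c_1$.

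In general, apply this argument to an inf-convolution of $v$. It satisfies the same viscosity inequality in a slightly smaller ball and is uniformly close to $v$. Its contact set is therefore contained in $\{v\le1\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
Let $u^\e(x)=\sup_y\{u(y)-|x-y|^2/(2\e)\}$. Since $A^{1/2}$ is Lipschitz, Ishii's lemma gives $\cL u^\e\ge-C-C'|x-y_x|^2/\e$ in the viscosity sense on compact subsets, where $y_x$ is a point attaining the supremum. The last term tends to $0$ uniformly, because $u$ is continuous. As $u^\e$ is semiconvex, the inequality $\cL u^\e\ge-C-1$ holds in the sense of measures for small $\e$. Writing $\cL=\operatorname{div}(AD\,\cdot)-(\operatorname{div}A)\cdot D$, we obtain Caccioppoli's inequality, which bounds $u^\e$ in $H^1_{\rm loc}$. The weak inequality passes to the limit, and it gives \eqref{wf} because $\operatorname{div}A$ is bounded.
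\end{proof}

\end{document}
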